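# The discrete Heisenberg group does not embed into the trace class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the word ball of radius $n$ in the three-dimensional discrete Heisenberg group has distortion $\asymp(\log n)^{1/4}$ in the trace class $S_1$. In particular, the group has no bi-Lipschitz embedding into $S_1$. This answers a question recorded by Naor, Pisier and Schechtman. The proof combines two Carleson-type estimates, coming from convexity of the trace norm and of an entropy functional, with an induction on scales.

## 1. Introduction

Let $\mathbb H=\mathbb C\times\mathbb R$, with Lebesgue measure and the product
$$(z,t)(z',t')=\big(z+z',\,t+t'+\tfrac12\operatorname{Im}\bar zz'\big).$$
Let $\mathbb H_{\mathbb Z}$ be the lattice generated by $(1,0)$ and $(i,0)$. Let $d_W$ be its word metric and $\mathcal B_n$ its word ball of radius $n$. We write $c_E(\mathcal B_n)$ for the least bi-Lipschitz distortion of $\mathcal B_n$ in a Banach space $E$.

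### Previous results

The continuous group does not embed into spaces with the Radon–Nikodým property [CK1, LeN]. This includes $\ell_1$ and $S_1$, but it gives no lower bound for the finite sets $\mathcal B_n$ in these spaces. For finite balls the following is known.

* If $E$ is $q$-uniformly convex, then $c_E(\mathcal B_n)\gtrsim_E(\log n)^{1/q}$. This is due to Lafforgue and Naor [LaN], improving [ANT].
* Cheeger and Kleiner [CK2] proved that $c_{\ell_1}(\mathcal B_n)\to\infty$. A small power of $\log n$ was obtained in [CKN]. Naor and Young proved that $c_{\ell_1}(\mathcal B_n)\asymp(\log n)^{1/4}$ [NY2], and that the answer is $\sqrt{\log n}$ in higher dimensions [NY1]. These lower bounds use the decomposition of $L_1$ metrics into cuts, which is not available in $S_1$.
* Naor, Pisier and Schechtman [NPS] proved that a finite-dimensional subspace $E\subset S_1$ has martingale cotype 2 constant $O(\sqrt{\log\dim E})$. Combined with [LaN], this obstructs embeddings into subspaces of dimension $n^{o(1)}$. It gives nothing for $S_1$ itself, since $|\mathcal B_n|\asymp n^4$.

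Whether the Heisenberg group embeds into $S_1$ is recorded as an open question in [NPS, §1.3], with a reference to Naor and Young. To our knowledge, no unbounded lower bound for $c_{S_1}(\mathcal B_n)$ was known.

### New results

**Theorem 1.** *For $n\ge2$ we have $c_{S_1}(\mathcal B_n)\asymp(\log n)^{1/4}$. In particular, $\mathbb H_{\mathbb Z}$ has no bi-Lipschitz embedding into $S_1$.*

The lower bound is new. The upper bound follows from [NY2], because $\ell_1\subset S_1$.

The lower bound comes from an inequality that is uniform in the matrix size. Let $\mathbb M_d$ be the complex $d\times d$ matrices, and let $\|\cdot\|$ be the **trace norm**. With $z=x+iy$, put
$$X=\partial_x-\tfrac y2\partial_t,\qquad Y=\partial_y+\tfrac x2\partial_t,\qquad Z=X+iY=2\partial_{\bar z}+\tfrac i2z\partial_t .$$
Write $\|F\|_1=\int_{\mathbb H}\|F\|$, $\|\nabla F\|_1=\|XF\|_1+\|YF\|_1$, and $R_qF(p)=F(pq)$. From now on all implicit constants, and all constants called $C$ or $c$, are absolute. In particular they do not depend on $d$.

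**Theorem 2.** *For $f\in C_c^\infty(\mathbb H;\mathbb M_d)$ let*
$$V_k(f)=2^{-k}\sup_{|s|\le4^k}\|R_{(0,s)}f-f\|_1 .$$
*Then for every finite $I\subset\mathbb Z$,*
$$\sum_{k\in I}V_k(f)\lesssim|I|^{3/4}\,\|\nabla f\|_1 .$$

This is a weak-$\ell_4$ bound, so it gives an $\ell_q$ bound for every $q>4$. For $q<4$ the $\ell_q$ bound fails already when $d=1$ [NY2]. We do not prove the strong $\ell_4$ bound for matrices.

The higher-dimensional discrete Heisenberg groups contain bi-Lipschitz copies of $\mathbb H_{\mathbb Z}$, so they do not embed into $S_1$ either. We do not determine their exact exponent.

### The method

The starting point is the idea of Ouyang and Xu [OX] that convexity of the target norm forces the oscillation of a vector-valued function, over all locations and scales, to satisfy a Carleson condition. By their theorem, that estimate fails in $S_1$ for every exponent. We keep the part that survives: the Jensen gaps of a convex functional are still summable over scales. We apply this twice.

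Split $N$ scales into $M$ blocks. For the trace norm of local averages of $Zf$, a typical block has gap $O(1/M)$. On such a block the polar part of $Zf$ is locally close to a fixed unitary $W$. Compress $f$ to the eigenspaces of $W$. Each compression has a horizontal direction in which its derivative is small, with total size $O(M^{-1/2})$. An automorphism of $\mathbb H$ fixing the centre makes both derivatives $O(M^{-1/4})$, and we apply the induction hypothesis to the block.

The compression discards the off-diagonal part of $f$. A second Carleson estimate, for an entropy functional, shows that it nevertheless loses little vertical oscillation at most scales.

Several ingredients have precedents. The link between a constant horizontal normal and vertical invariance goes back to [FSS] and is used in [CK2]. Monotone quantities across scales are used in [CKN], vertical Littlewood–Paley theory in [LaN], and the stretching automorphisms in [NY2]. The one substantial external input to our lower bound is the recovery theorem of [JRSWW], stated below.

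## 2. Two matrix lemmas

For $A\in\mathbb M_d$ write $A=\operatorname{Re}A+i\operatorname{Im}A$ with Hermitian parts, and set
$$\operatorname{def}(A)=\|A\|-\operatorname{Re}\operatorname{tr}A .$$
This function is subadditive and positively homogeneous, and $0\le\operatorname{def}(A)\le2\|A\|$.

Given $0<\alpha\le\frac12$, define $\mathcal L:\mathbb M_{2d}\to\mathbb M_d$ on $2\times2$ block matrices by
$$\mathcal LQ=(1+i\alpha)Q_{11}+(1-i\alpha)Q_{22}.$$

**Lemma 3.** *Let $A\in\mathbb M_d$.*

*(a) If $0<\mu\le1$, then $\operatorname{def}(\mu\operatorname{Re}A+i\mu^{-1}\operatorname{Im}A)\le\mu^{-3}\operatorname{def}(A)$.*

*(b) There is $Q\ge0$ in $\mathbb M_{2d}$ with $\operatorname{tr}Q\le2\|A\|$ and $\|A-\mathcal LQ\|\le\alpha^{-2}\operatorname{def}(A)$.*

*Proof.* (a) Let $A'=\mu\operatorname{Re}A+i\mu^{-1}\operatorname{Im}A$. Choose a unitary $U$ with $\operatorname{tr}U^*A'=\|A'\|$. Its Hermitian parts $U_1=\operatorname{Re}U$ and $U_2=\operatorname{Im}U$ commute, and $U_1^2+U_2^2=1$. Put $U'=1+\mu^4(U_1-1)+i\mu^2U_2$. Then
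$$U'^*U'=1-\mu^4(1-\mu^4)(1-U_1)^2\le1 .$$
Hence $\operatorname{def}(A')=\mu^{-3}\operatorname{Re}\operatorname{tr}\big((U'-1)^*A\big)\le\mu^{-3}\operatorname{def}(A)$.

(b) If $\alpha^{-2}\operatorname{def}(A)\ge\|A\|$, take $Q=0$. Otherwise write $A=U|A|$ with $U$ unitary. Put $G=U-1$, $c_\pm=\frac12(1\mp i/\alpha)$, and
$$Q^\pm=\tfrac12(1+c_\pm G)\,|A|\,(1+c_\pm G)^*,\qquad Q=Q^+\oplus Q^- .$$
Since $\sum_\pm(1\pm i\alpha)c_\pm=2$ and $\sum_\pm(1\pm i\alpha)\bar c_\pm=0$,
$$\mathcal LQ=A+\tfrac14(1+\alpha^{-2})\,G|A|G^* .$$
The positive matrix $G|A|G^*$ has trace $2\operatorname{def}(A)$, which gives the error bound. Finally, $\operatorname{tr}Q=\operatorname{Re}\operatorname{tr}\mathcal LQ\le2\|A\|$. ∎

A *channel* is a completely positive trace-preserving map. Channels contract the trace norm on all matrices. For $Q\ge0$ let $\mathsf H(Q)=-\operatorname{tr}Q\log Q$. For density matrices let $D(\rho\Vert\rho_0)=\operatorname{tr}\rho(\log\rho-\log\rho_0)$.

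**Recovery theorem** ([JRSWW, Theorem 2.1 and Remark 2.2]). *For every channel $\mathcal N$ and density matrix $\rho_0$ there is a channel $\mathcal R$ such that, for all density matrices $\rho$ supported in the support of $\rho_0$,*
$$D(\rho\Vert\rho_0)-D(\mathcal N\rho\Vert\mathcal N\rho_0)\ge-2\log\big\|\sqrt\rho\,\sqrt{\mathcal R\mathcal N\rho}\,\big\| .$$

By the Fuchs–van de Graaf inequality, the right side is at least $\frac14\|\rho-\mathcal R\mathcal N\rho\|^2$.

Let $W=\sum_\nu\zeta_\nu e_\nu$ be the spectral decomposition of a unitary in $\mathbb M_d$. Put $E_W(A)=\sum_\nu e_\nu Ae_\nu$. This is a channel, and $E_W(WA)=WE_W(A)$. For $Q\ge0$ in $\mathbb M_{2d}$ define the positively homogeneous functional
$$\Psi_W(Q)=\mathsf H\big(E_W(Q_{11}+Q_{22})\big)-\mathsf H(Q).$$

**Lemma 4.** *Suppose $W$ has at most $N$ distinct eigenvalues.*

*(a) $|\Psi_W(Q)|\le\log(2N)\operatorname{tr}Q$.*

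*(b) Let $Q=\sum_\tau Q_\tau$ be a finite sum of positive matrices. Then $\Lambda=\sum_\tau\Psi_W(Q_\tau)-\Psi_W(Q)\ge0$. There are numbers $\varepsilon_\tau\ge0$ with $\sum_\tau\varepsilon_\tau\le2\sqrt{\Lambda\operatorname{tr}Q}$ such that every complex combination $F=\sum_\tau c_\tau Q_\tau$ satisfies*
$$\|\mathcal LF\|\le\frac{1+\alpha}{1-\alpha}\Big(\|E_W\mathcal LF\|+\sum_\tau|c_\tau|\varepsilon_\tau\Big).$$

*Proof.* The channel $\mathcal NQ=E_W(Q_{11}+Q_{22})$ has at most $2N$ Kraus operators. So it has a Stinespring dilation with environment of dimension at most $2N$. Subadditivity of entropy and the Araki–Lieb inequality give (a).

For (b), discard zero terms and normalize $\operatorname{tr}Q=1$. Write $Q_\tau=p_\tau\rho_\tau$ with density matrices $\rho_\tau$. Take $\mathcal R$ from the recovery theorem with $\rho_0=Q$, and put $\varepsilon_\tau=\|Q_\tau-\mathcal R\mathcal NQ_\tau\|$. Then
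$$\Lambda=\sum_\tau p_\tau\big[D(\rho_\tau\Vert Q)-D(\mathcal N\rho_\tau\Vert\mathcal NQ)\big]\ge\frac14\sum_\tau\frac{\varepsilon_\tau^2}{p_\tau}\ge\frac14\Big(\sum_\tau\varepsilon_\tau\Big)^2 .$$
We have $\|\mathcal NF-E_W\mathcal LF\|\le\alpha\|F\|$. Since $\mathcal R$ is a linear contraction,
$$\|F\|\le\|\mathcal NF\|+\sum_\tau|c_\tau|\varepsilon_\tau\le\|E_W\mathcal LF\|+\alpha\|F\|+\sum_\tau|c_\tau|\varepsilon_\tau .$$
Now use $\|\mathcal LF\|\le(1+\alpha)\|F\|$. ∎

## 3. The quantity to be estimated

Let $|q|_c$ be the Carnot–Carathéodory distance from $q$ to the identity, so $|(z,t)|_c\asymp|z|+|t|^{1/2}$. Integration along horizontal curves gives
$$\|R_qF-F\|_1\le|q|_c\,\|\nabla F\|_1. \tag{1}$$
For an integrable function or finite measure $\xi$ on $\mathbb H$, write $R(\xi)=\int R_q\,d\xi(q)$.

### Vertical multipliers

Fix a real even $\chi\in C_c^\infty(-2,2)$ equal to $1$ on $[-1,1]$. Let $\beta(\lambda)=\mathbf 1_{\lambda>0}\,(\chi(\lambda/4)-\chi(\lambda))$, which is smooth and supported in $[1,8]$. Define
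$$L_k=\chi(-4^ki\partial_t),\qquad\Delta_k=\beta(-4^ki\partial_t),\qquad v_k(f)=2^{-k}\|\Delta_kf\|_1 .$$
These operators are convolutions in $t$ with dilates of fixed Schwartz functions. They are uniformly bounded on $L_1$ and commute with $X$, $Y$ and $R_q$. The kernel of $L_k$ is real and has integral $1$. By (1) and the supports of the symbols,
$$\|F-L_kF\|_1\lesssim2^k\|\nabla F\|_1,\qquad L_jL_k=L_k\quad(j<k). \tag{2}$$

### A reproducing formula

Put
$$\psi(z,t)=-\frac1{4\pi^2z}\int\beta(\lambda)e^{-i\lambda t-\lambda|z|^2/4}\,d\lambda,$$
and let $\psi_k(z,t)=16^{-k}\psi(2^{-k}z,4^{-k}t)$ and $T_k=R(\psi_k)$.

The operator $Z$ annihilates $e^{-i\lambda t-\lambda|z|^2/4}$, and $Z(1/z)=2\pi\delta_0(z)$. Hence
$$-Z\psi=\delta_0(z)\cdot\frac1{2\pi}\int\beta(\lambda)e^{-i\lambda t}\,d\lambda .$$
Integration by parts and scaling give the first identity below on Schwartz functions. The second follows from the support of $\beta$:
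$$T_kZ=2^{-k}\Delta_k,\qquad T_kL_j=0\quad(k<j). \tag{3}$$
Since $z\psi$ is a Schwartz function,
$$\|\psi_k\|_1\lesssim1,\qquad\int|q|_c|\psi_k(q)|\,dq\lesssim2^k,\qquad\|R_q\psi_k-\psi_k\|_1\lesssim(2^{-k}|q|_c)^{1/2}. \tag{4}$$
For the last bound, scale to $k=0$ and assume $r=|q|_c\le1$. Split $\psi$ smoothly at $|z|\asymp r$. The inner piece has $L_1$ norm $O(r)$. The outer piece has gradient of $L_1$ norm $O(\log(2/r))$, and (1) applies to it.

### Admissible pairs

A pair $(f,g)$ of Schwartz functions $\mathbb H\to\mathbb M_d$ is *$j$-admissible* if $f$ is Hermitian-valued and
$$L_j(g-Zf)=g-Zf .$$
Thus $g$ agrees with $Zf$ except at low vertical frequencies. By (2), the pair is then $j'$-admissible for all $j'\le j$. By (3) and (4),
$$2^{-k}\Delta_kf=T_kg,\qquad v_k(f)\lesssim\|g\|_1\qquad(k<j). \tag{5}$$

For $0<\theta\le1$ set
$$\Gamma_\theta(g)=\theta\|g\|_1+\theta^{-3}\int_{\mathbb H}\operatorname{def}(g).$$
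Let $K(N,\theta)$ be the least constant such that
$$\sum_{k\in I}v_k(f)\le K(N,\theta)\,N^{3/4}\,\Gamma_\theta(g) \tag{6}$$
for all $d$ and $j$, all $j$-admissible pairs, and all sets $I$ of at most $N$ integers smaller than $j$. By (5), $K(N,\theta)\lesssim N^{1/4}/\theta$.

**Lemma 5.** *(a) If $0<\theta'\le\theta\le1$, then $K(N,\theta')\le(1+\theta^4)K(N,\theta)$.*

*(b) For $f,g,I$ as in (6) and any unitary $W\in\mathbb M_d$,*
$$\sum_{k\in I}v_k(E_Wf)\le K(N,\theta)\,N^{3/4}\,\Gamma_\theta(W^*g).$$

*Proof.* (a) Let $\mu=\theta'/\theta$ and $\mathsf s(x,y,t)=(\mu x,\mu^{-1}y,t)$. For a $j$-admissible pair $(f,g)$ put
$$f'=f\circ\mathsf s,\qquad g'=(\mu\operatorname{Re}g+i\mu^{-1}\operatorname{Im}g)\circ\mathsf s .$$
We have $\operatorname{Re}Zf=Xf$, $\operatorname{Im}Zf=Yf$, and $Zf'=(\mu Xf+i\mu^{-1}Yf)\circ\mathsf s$. So $(f',g')$ is $j$-admissible. Also $v_k(f')=v_k(f)$, because $\mathsf s$ preserves measure and the coordinate $t$. Lemma 3(a) gives
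$$\int\operatorname{def}(g')\le\mu^{-3}\int\operatorname{def}(g),\qquad\|g'\|_1\le\mu\|g\|_1+\mu^{-3}\int\operatorname{def}(g).$$
Therefore $\Gamma_\theta(g')\le(1+\theta^4)\Gamma_{\theta'}(g)$.

(b) Let $\mathsf r_\nu(z,t)=(\zeta_\nu z,t)$. Since $Z(F\circ\mathsf r_\nu)=\bar\zeta_\nu(ZF)\circ\mathsf r_\nu$, each pair
$$\big((e_\nu fe_\nu)\circ\mathsf r_\nu,\ (e_\nu W^*ge_\nu)\circ\mathsf r_\nu\big)$$
is $j$-admissible. Apply (6) to each pair and add. Then use $\sum_\nu\|e_\nu Ae_\nu\|\le\|A\|$ and its consequence $\sum_\nu\operatorname{def}(e_\nu Ae_\nu)\le\operatorname{def}(A)$. ∎

## 4. Nested partitions of unity

Fix $0\le\phi\in C_c^\infty(\mathbb H)$ with $\sum_{\gamma\in\mathbb H_{\mathbb Z}}\phi(\gamma^{-1}p)=1$, and fix a top level $J\in\mathbb Z$. For $j\le J$ and a tuple of lattice points $\omega=(\gamma_j,\dots,\gamma_J)$ put
$$w_\omega(z,t)=\prod_{l=j}^J\phi\big(\gamma_l^{-1}(2^{-l}z,4^{-l}t)\big).$$
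Let $\Omega_j$ be the set of such tuples with $w_\omega\not\equiv0$. For $i\le j$ and $\omega\in\Omega_j$, let $\Omega_i(\omega)$ be the finite set of $\tau\in\Omega_i$ that extend $\omega$.

The support of $w_\omega$ has diameter $O(2^j)$, and
$$\sum_{\omega\in\Omega_j}w_\omega=1,\qquad\sum_{\tau\in\Omega_i(\omega)}w_\tau=w_\omega,\qquad\sum_{\omega\in\Omega_j}|\nabla w_\omega|\lesssim\sum_{l\ge j}2^{-l}\lesssim2^{-j}. \tag{7}$$
The last bound gives $\sum_\omega|w_\omega(pq)-w_\omega(p)|\lesssim2^{-j}|q|_c$. Consequently,
$$\sum_{\omega\in\Omega_j}\|R(\xi)(w_\omega F)-w_\omega R(\xi)F\|_1\lesssim2^{-j}\|F\|_1\int|q|_c\,d|\xi|(q). \tag{8}$$

For $g\in L_1(\mathbb H;\mathbb M_d)$ write $g_\tau=\int w_\tau g$. Choose points $q_\tau\in\operatorname{supp}w_\tau$. For $\xi\in L_1(\mathbb H)$ put $\xi^\tau(p)=\xi(p^{-1}q_\tau)$, so that $\|\xi^\tau\|_1=\|\xi\|_1$. Then
$$\sum_{\omega\in\Omega_j}\Big\|R(\xi)(w_\omega g)-\sum_{\tau\in\Omega_i(\omega)}\xi^\tau g_\tau\Big\|_1\le\|g\|_1\sup_{|q|_c\le C2^i}\|R_q\xi-\xi\|_1 . \tag{9}$$
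Indeed, $R(\xi)(w_\tau g)(p)=\int\xi(p^{-1}q)w_\tau(q)g(q)\,dq$, and
$$\int|\xi(p^{-1}q)-\xi(p^{-1}q_\tau)|\,dp=\|R_{q_\tau^{-1}q}\xi-\xi\|_1 .$$

## 5. Induction on scales

**Proposition 6.** *Let $m\ge48$ be an integer. Put $N=2^m$, $M=2^{\lfloor m/3\rfloor}$ and $\alpha=N^{-1/48}$. For $\alpha\le\theta\le1$,*
$$K(N,\theta)\le(1+C\alpha)\,K\big(N/M,\ \theta M^{-1/4}\big)+C\alpha .$$

*Proof.* Take $f,g,I$ as in (6), with $I$ nonempty and $\|g\|_1=1$. Put $N'=N/M$ and $\ell=2m$, so that $2^{-\ell/2}=1/N$. Use the partitions of Section 4 with $J=\max I$. Write $u_k=T_kg$, so that $v_k(f)=\|u_k\|_1$ for $k\in I$.

**Step 1. The Carleson estimate for the norm.**

The numbers $\Phi_j=\sum_{\omega\in\Omega_j}\|g_\omega\|$ are nonincreasing in $j$ and lie in $[0,1]$. They also satisfy
$$\Phi_j\ge\operatorname{Re}\operatorname{tr}\int g=1-\int\operatorname{def}(g).$$
Split $I$, in increasing order, into at most $M$ blocks $B$ with at most $N'$ elements each. Put $\delta_B=\Phi_{\min B}-\Phi_{\max B}$. Telescoping gives
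$$\sum_B\delta_B\le\min\Big\{1,\int\operatorname{def}(g)\Big\}. \tag{10}$$

In the rest of this step and in Steps 2 and 3, fix a block $B$. Let $a=\min B$, $b=\max B$ and
$$B^\circ=\{k\in B:\ a+3\ell\le k\le b-2\ell\}.$$
By (5), the scales in $B\setminus B^\circ$ contribute $O(m)$ to $\sum_kv_k(f)$. We may assume that $B^\circ$ is nonempty.

For $\sigma\in\Omega_b$, take a unitary from the polar decomposition of $g_\sigma$. Round its eigenvalues to $N$-th roots of unity, and call the result $W_\sigma$. The rounding changes the unitary by at most $\pi/N$ in operator norm.

For $\omega\in\Omega_j(\sigma)$ with $j\le b$, write $W_\omega=W_\sigma$, $E_\omega=E_{W_\sigma}$ and $\Psi_\omega=\Psi_{W_\sigma}$. Then
$$\sum_{\tau\in\Omega_a}\operatorname{def}(W_\tau^*g_\tau)=\Phi_a-\sum_{\sigma\in\Omega_b}\operatorname{Re}\operatorname{tr}W_\sigma^*g_\sigma\le\delta_B+\frac\pi N . \tag{11}$$

**Step 2. The Carleson estimate for entropy.**

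For $\tau\in\Omega_a$, let $Q_\tau$ be given by Lemma 3(b) for $A=W_\tau^*g_\tau$. For $a\le j\le b$ and $\omega\in\Omega_j$, put $Q_\omega=\sum_{\tau\in\Omega_a(\omega)}Q_\tau$. By (11),
$$\sum_{\omega\in\Omega_j}\operatorname{tr}Q_\omega\le2,\qquad\sum_{\omega\in\Omega_j}\|g_\omega-W_\omega\mathcal LQ_\omega\|\le\alpha^{-2}\Big(\delta_B+\frac\pi N\Big). \tag{12}$$

By Lemma 4, the numbers $\Theta_j=\sum_{\omega\in\Omega_j}\Psi_\omega(Q_\omega)$ are nonincreasing on $[a,b]$, and $|\Theta_j|\le2\log(2N)$. For $k\in B^\circ$ put $\eta_k=(\Theta_{k-\ell}-\Theta_{k+\ell})^{1/2}$. Each difference $\Theta_j-\Theta_{j+1}$ occurs in at most $2\ell$ of the $\eta_k^2$. Hence
$$\sum_{k\in B^\circ}\eta_k^2\lesssim m^2,\qquad\sum_{k\in B^\circ}\eta_k\lesssim m\sqrt{N'} . \tag{13}$$

Fix $k\in B^\circ$. For $\omega\in\Omega_{k+\ell}$ define
$$F_\omega(p)=\sum_{\tau\in\Omega_{k-\ell}(\omega)}\psi_k^\tau(p)\,Q_\tau .$$
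Apply (8) and (9) with $\xi=\psi_k$. By (4), the two errors are $O(2^{-\ell})$ and $O(2^{-\ell/2})$. Together with (12) at level $k-\ell$, this gives
$$\sum_{\omega\in\Omega_{k+\ell}}\|w_\omega u_k-W_\omega\mathcal LF_\omega\|_1\lesssim\alpha^{-2}\Big(\delta_B+\frac1N\Big). \tag{14}$$

Apply Lemma 4(b) to $Q_\omega=\sum_{\tau\in\Omega_{k-\ell}(\omega)}Q_\tau$ with $c_\tau=\psi_k^\tau(p)$. The numbers $\varepsilon_\tau$ do not depend on $p$. Integrate in $p$ and sum over $\omega$. Cauchy–Schwarz and the first bound in (12) give
$$\sum_\omega\|\mathcal LF_\omega\|_1\le\frac{1+\alpha}{1-\alpha}\sum_\omega\|E_\omega\mathcal LF_\omega\|_1+C\eta_k .$$
Left multiplication by $W_\omega$ is an isometry that commutes with $E_\omega$. So we may use (14) on both sides, and then sum the weights by (7). We obtain
$$v_k(f)\le\frac{1+\alpha}{1-\alpha}\sum_{\sigma\in\Omega_b}\|w_\sigma E_\sigma u_k\|_1+C\eta_k+C\alpha^{-2}\Big(\delta_B+\frac1N\Big). \tag{15}$$

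**Step 3. Localization to admissible pairs.**

Put $b'=b-\ell$ and $h=f-L_{b'}f$. Admissibility gives $g=Zh+L_{b'}g$. Since $h$ is Hermitian, $\|\nabla h\|_1\le2\|Zh\|_1\lesssim1$. Since $L_{b'+1}h=0$, (2) gives $\|h\|_1\lesssim2^{b'}$. By (7),
$$\sum_{\sigma\in\Omega_b}\big\||\nabla w_\sigma|\,h\big\|_1\lesssim2^{-\ell},\qquad\sum_{\sigma\in\Omega_b}\|\nabla(w_\sigma h)\|_1\lesssim1 . \tag{16}$$

Let $\varphi_0\in C_c^\infty(\mathbb H)$ be a fixed probability density. Put
$$r_1=2^{a+\ell},\qquad r_2=2^{a+2\ell},\qquad\varphi(z,t)=r_1^{-2}r_2^{-2}\varphi_0(z/r_1,\,t/r_2^2),\qquad P=R(\varphi).$$
Then $\|\nabla\varphi\|_1\lesssim1/r_1$, and $|q|_c\lesssim r_2$ on the support of $\varphi$.

Direct differentiation gives $ZR_{(z',t')}=R_{(z',t')}(Z-iz'\partial_t)$. Hence $[Z,P]=R(iz\,\partial_t\varphi)$. This kernel has $L_1$ norm $O(r_1r_2^{-2})$, is supported in $|t|\lesssim r_2^2$, and has integral zero on every vertical line. So (1) gives
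$$\|[Z,P]F\|_1\lesssim\frac{r_1}{r_2}\|\nabla F\|_1=2^{-\ell}\|\nabla F\|_1 . \tag{17}$$

For $\sigma\in\Omega_b$ define
$$f^\sigma=P(w_\sigma h),\qquad g^\sigma=Zf^\sigma+PL_{b'-1}(w_\sigma L_{b'}g).$$
By (2), this pair is $(b'-2)$-admissible, and every $k\in B^\circ$ is smaller than $b'-2$. Moreover,
$$g^\sigma-P(w_\sigma g)=[Z,P](w_\sigma h)+P\big((Zw_\sigma)h\big)+P\,[L_{b'-1},w_\sigma]\,L_{b'}g .$$
Estimate the first two terms by (16) and (17), and the third by (8). This gives
$$\sum_\sigma\|g^\sigma-P(w_\sigma g)\|_1\lesssim2^{-\ell}. \tag{18}$$

We draw two consequences. First, let $k\in B^\circ$. Since $T_kR_q=R(R_{q^{-1}}\psi_k)$, (4) shows that $T_k(P-1)$ has norm $O((2^{-k}r_2)^{1/2})=O(1/N)$ on $L_1$. With (18) and (8), this gives $\sum_\sigma\|T_kg^\sigma-w_\sigma u_k\|_1\lesssim1/N$. By (5), $T_kg^\sigma=2^{-k}\Delta_kf^\sigma$. Therefore
$$\sum_\sigma\|w_\sigma E_\sigma u_k\|_1\le\sum_\sigma v_k(E_\sigma f^\sigma)+\frac CN . \tag{19}$$

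Second, (18), (9) and (1) give
$$\sum_\sigma\Big\|g^\sigma-\sum_{\tau\in\Omega_a(\sigma)}\varphi^\tau g_\tau\Big\|_1\lesssim2^{-\ell}+\frac{2^a}{r_1}\lesssim\frac1N .$$
Each $\varphi^\tau$ is a probability density. Subadditivity of $\operatorname{def}$ and (11) now give
$$\sum_\sigma\|g^\sigma\|_1\le1+\frac CN,\qquad\sum_\sigma\int\operatorname{def}(W_\sigma^*g^\sigma)\le\delta_B+\frac CN . \tag{20}$$

**Step 4. Summation.**

Put $\theta'=\theta M^{-1/4}$ and $K'=K(N',\theta')$. Apply Lemma 5(b) to each pair $(f^\sigma,g^\sigma)$ and use (20):
$$\sum_{k\in B^\circ}\sum_\sigma v_k(E_\sigma f^\sigma)\le K'(N')^{3/4}\Big(\theta'+(\theta')^{-3}\Big(\delta_B+\frac CN\Big)\Big).$$
The choice of $\theta'$ gives
$$M(N')^{3/4}\theta'=N^{3/4}\theta,\qquad(N')^{3/4}(\theta')^{-3}=N^{3/4}\theta^{-3}.$$
Combine this with (13), (15) and (19), and sum over the blocks using (10):
$$\sum_{k\in I}v_k(f)\le\frac{1+\alpha}{1-\alpha}K'N^{3/4}\Big(\Gamma_\theta(g)+\frac{CM}{\theta^3N}\Big)+C\big(Mm\sqrt{N'}+\alpha^{-2}N'\big).$$
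The last term includes the $O(Mm)$ contribution of the discarded scales.

It remains to compare the errors with $\Gamma_\theta(g)\ge\theta\ge\alpha$. We have $\theta^{-4}M/N\le N^{1/12-2/3}\le\alpha$, so $M/(\theta^3N)\le\alpha\Gamma_\theta(g)$. Also $M\sqrt{N'}\le N^{2/3}$, $N'\le2N^{2/3}$ and $m\lesssim\alpha^{-2}$. So the last term is at most a constant times
$$\alpha^{-2}N^{2/3}=\alpha^2N^{3/4}\le\alpha N^{3/4}\Gamma_\theta(g).$$
This proves the proposition. ∎

## 6. Proofs of the theorems

*Proof of Theorem 2.* Put $\alpha_m=2^{-m/48}$ and $K_m=K(2^m,\alpha_m)$. For $0\le m<48$, the bound stated after (6) gives $K_m\lesssim1$.

For $m\ge48$, let $m'=m-\lfloor m/3\rfloor$. In Proposition 6 we have $\theta M^{-1/4}\le2^{-m/16}\le\alpha_{m'}$, and $\alpha_{m'}^4\le\alpha_m$. So that proposition and Lemma 5(a) give
$$1+K(2^m,\theta)\le(1+C\alpha_m)(1+K_{m'})\qquad(\alpha_m\le\theta\le1).$$
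Take $\theta=\alpha_m$ and iterate. Since $\prod_m(1+C\alpha_m)<\infty$, we get $\sup_mK_m<\infty$. Taking $\theta=1$ then gives $\sup_mK(2^m,1)<\infty$.

By taking real and imaginary parts, we may assume that $f$ is Hermitian. The pair $(f,Zf)$ is $j$-admissible for every $j$, and $\Gamma_1(Zf)\le3\|\nabla f\|_1$. Hence, for every finite $I$,
$$\sum_{k\in I}v_k(f)\lesssim|I|^{3/4}\|\nabla f\|_1 . \tag{21}$$

Next, $(L_{k-1}-L_k)f=\Delta_kf+(\Delta_kf)^*$ and $\Delta_k=L_{k-2}\Delta_k$. The operator $(R_{(0,s)}-1)L_k$ has norm $O(\min\{1,|s|4^{-k}\})$ on $L_1$. With (2), this shows that
$$R_{(0,s)}f-f=\sum_{k\in\mathbb Z}(R_{(0,s)}-1)(L_{k-1}-L_k)f$$
in $L_1$. It also gives
$$V_j(f)\lesssim2^{-j}\sum_k\min\{1,4^{j-k}\}\,2^kv_k(f)=\sum_k2^{-|j-k|}v_k(f).$$
Sum over $j\in I$ and apply (21) to the translates of $I$. ∎

*Proof of Theorem 1.* Only the lower bound remains, and we may assume that $n$ is large. Finite matrices are dense in $S_1$. So it suffices to consider a map $F:\mathcal B_n\to\mathbb M_d$ that vanishes at the identity and satisfies
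$$d_W(\gamma,\gamma')\le\|F(\gamma)-F(\gamma')\|\le D\,d_W(\gamma,\gamma').$$
We may assume $D\le\sqrt n$.

On $\mathbb H_{\mathbb Z}$ the word metric is comparable to the Carnot–Carathéodory metric. Let $r=cn$ with $c$ small. For $|p|_c\le3r$, the sum
$$\tilde F(p)=\sum_\gamma\phi(\gamma^{-1}p)F(\gamma)$$
involves only points of $\mathcal B_n$, all within bounded distance of $p$. Thus, on this ball,
$$\|X\tilde F\|+\|Y\tilde F\|\lesssim D,\qquad\|\tilde F\|\lesssim Dr,\qquad\|\tilde F(p)-\tilde F(q)\|\ge c\,|p^{-1}q|_c-CD .$$

Multiply $\tilde F$ by a smooth cutoff that equals $1$ for $|p|_c\le2r$, is supported in $|p|_c<3r$, and has horizontal gradient $O(1/r)$. Call the result $f$. Then $\|\nabla f\|_1\lesssim Dr^4$.

Integrating $\|f(p\,(0,4^k))-f(p)\|$ over $|p|_c\le r$ shows that $V_k(f)\gtrsim r^4$ whenever $CD\le2^k\le cr$, for suitable absolute constants. There are $\asymp\log n$ such integers $k$. Theorem 2 therefore gives
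$$r^4\log n\lesssim(\log n)^{3/4}\,Dr^4 ,$$
that is, $D\gtrsim(\log n)^{1/4}$. ∎
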